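\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Qp}{\overline{\QQ}_p}
\newcommand{\M}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calH}{\mathcal H}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\End}{End}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1.}\ }

\title[Algebraic points on no Teichm\"uller curve]
{Algebraic points of the moduli space of curves that lie on no Teichm\"uller curve}
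\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H10, 32G15, 11G20, 14G22}
\keywords{Teichm\"uller curves, quadratic differentials, $p$-adic periods}

\begin{document}

\begin{abstract}
We study whether the Teichm\"uller curves exhaust the algebraic points of the
moduli space of curves. By Belyi's theorem they do if one may add marked
points. We show that without marked points they do not, in any genus
$g\geq 2$. The algebraic points of bounded degree that lie on no Teichm\"uller
curve are even dense in the complex topology.

The proof exhibits, for every large prime $p$, an explicit $p$-adic open set of
totally degenerate curves that no Teichm\"uller curve meets. It follows the
spectral cover of an arbitrary quadratic differential on such a curve through
the levels of its semistable reduction and compares two of its $p$-adic periods.
\end{abstract}

\maketitle
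\tableofcontents

\section{Introduction}

The Teichm\"uller curves form a countable dense collection of algebraic curves
in the moduli space $\M_g$, and each of them is defined over a number field
\cite{McM09}. A very general point of $\M_g(\CC)$ lies on none of them. This
counting argument says nothing about $\M_g(\Qbar)$, which is itself countable.
In this paper we decide whether every algebraic point of $\M_g$ lies on a
Teichm\"uller curve.

The question asks for a strong form of Belyi's theorem \cite{Bel79}. If $X$ is
defined over $\Qbar$, a quadratic differential on $\PP^1$ with simple poles at
$0,1,\infty$ and at one more point pulls back under a Belyi map to a
differential that generates a Teichm\"uller curve. The pullback has poles in
general, so this curve lives in some $\M_{g,n}$. The point is whether poles can
be avoided.

\head{The main result}
Throughout, a \emph{Teichm\"uller curve} in $\M_g$ is the image of the
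Teichm\"uller disc of a holomorphic quadratic differential whose Veech group is
a lattice \cite{Vee89}. The differential need not be a square.

\begin{theorem}\label{thm:global}
For every $g\geq 2$ there are points of $\M_g(\Qbar)$ that lie on no
Teichm\"uller curve. More precisely, there is $d=d(g)$ such that the points with
this property and of degree at most $d$ over $\QQ$ are dense in $\M_g(\CC)$ for
the complex topology.
\end{theorem}

Square-tiled surfaces and pillowcase covers generate Teichm\"uller curves
\cite{GJ00}. This gives the following limit to possible improvements of Belyi's
theorem.

\begin{corollary}
In every genus $g\geq2$ there is a curve over $\Qbar$ that has no cover of an
elliptic curve branched over a single point, and no cover of $\PP^1$ that is
unramified outside four fibers and ramified at every point of these four fibers.
\end{corollary}

\head{Totally degenerate curves}
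Theorem~\ref{thm:global} follows from a local statement. Let $\Gamma$ be the
trivalent graph obtained from a trivalent tree with $g$ leaves by attaching a
loop to every leaf. (For $g=2$ the tree is a single edge.) We call the edges of
the tree \emph{bridges}, and we number the loops from $1$ to $g$. Plumbing
three-pointed projective lines along $\Gamma$ with $p$-adic parameters
$t=(t_e)$ gives a smooth curve $X_t$ of genus $g$, see
Section~\ref{sec:models}.

\begin{theorem}\label{thm:local}
For every $g\geq 2$ there is a prime $\ell$ such that the following holds for all
sufficiently large primes $p$. Let $\pi\in\Qp$ with $\pi^\ell=p$, and let
$t_e=\pi(1+\theta_e)\in\Qp$ with
\begin{equation}\label{eq:parameters}
\val(\theta_e)\geq 1\quad\text{if $e$ is a bridge},\qquad
\val(\theta_e)=\frac{i+1}{p}\quad\text{if $e$ is the $i$-th loop}.
\end{equation}
Then $X_t$ lies on no Teichm\"uller curve, for any isomorphism $\Qp\cong\CC$.
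In particular the Teichm\"uller curves are not dense in $\M_g(\Qp)$.
\end{theorem}

The parameters \eqref{eq:parameters} generate a ramified extension of $\QQ_p$,
and the proof needs this. We obtain no statement about $\M_g(\QQ)$, and we do not
treat $\M_{g,n}$ for fixed $n>0$.

\head{Comparison with earlier work}
We have not found the question treated in the literature. Ellenberg and
McReynolds \cite{EM12} prove a different analog of Belyi's theorem: every curve
over $\Qbar$ is \emph{birational to} a Teichm\"uller curve. Kremer \cite{Kre10}
constructs Mumford curves that do lie on Teichm\"uller curves.

For Teichm\"uller curves generated by squares of abelian differentials the
answer follows from M\"oller's theorem \cite{Mol06a}. The Jacobian of any point
on such a curve is non-simple or has real multiplication. For a quadratic
differential $q$ that is not a square, the same theorem constrains the Jacobian
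of the spectral cover $\lambda^2=q$ instead. So one has to exclude all points of
the Hitchin base $H^0(X,K_X^2)$ at once, with no bound on their degree or height.

This separates our problem from other results on algebraic points outside
countably many subvarieties. The constructions of abelian varieties isogenous to
no Jacobian by Chai and Oort \cite{CO12}, Tsimerman \cite{Tsi12} and Masser and
Zannier \cite{MZ20} use the arithmetic of the abelian variety attached to the
point itself. Closest to our approach is the work of Maulik and Poonen
\cite{MP12}, from which we take the idea of finding algebraic points in a
$p$-adic open set. They show that the jumping locus of the Picard number is
$p$-adically nowhere dense in a family with good reduction. The spectral covers
of a fixed curve do not have good reduction, however, and nowhere density is not
preserved when $q$ is forgotten.

\head{The spectral cover level by level}
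Suppose that $q$ generates a Teichm\"uller curve through $X_t$. In
Section~\ref{sec:periods} we show that the relative $p$-adic periods of
$\lambda=\sqrt q$ span at most a line over a field $F$ of bounded degree over
$\QQ_p$, and that the residues of $\lambda$ on annuli lie in $F$. We then describe
the spectral cover by rescaling $q$ on subdomains of $X_t$. This is the $p$-adic
form of the level-wise description by multi-scale differentials \cite{BCGGM},
which Horn and M\"oller \cite{HM} apply to the spectral covers of a fixed stable
curve. We integrate on the pieces as in \cite{Col89} and \cite{KRZB16}.

The rational pieces are treated in Section~\ref{sec:models}. The main difficulty
comes from pieces of genus one, since their moduli may be arbitrarily ramified
over $\QQ_p$. We exclude these in Section~\ref{sec:elliptic} by iterating the
Cartier operator. In Section~\ref{sec:proof} we descend from the top level to two
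different loops of $\Gamma$. Each of them produces a period that remembers its
parameter $\theta_e$, and the two periods cannot lie on one $F$-line.

\section{Veech surfaces and their $p$-adic periods}\label{sec:periods}

In this section we recall the algebraic properties of Veech surfaces and
translate them into a statement about a $p$-adic primitive.

\head{Real multiplication and torsion}
Let $X$ be a curve of genus $g\geq2$ over an algebraically closed field of
characteristic zero, and let $0\neq q\in H^0(X,K_X^2)$. Let $\Sigma\to X$ be the
normalization of the spectral cover, $\sigma$ its involution, and $\lambda$ the
anti-invariant holomorphic one-form on $\Sigma$ whose square is the pullback of
$q$. Let $\Sigma_0$ be a connected component of $\Sigma$. Its genus is at most
$4g-3$.

\begin{definition}
The differential $q$ is of \emph{Veech type} if there are a number field $k$, an
abelian variety $A$ of dimension $[k:\QQ]\leq 4g-3$ with a unital embedding
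$k\subset\End(A)\otimes\QQ$, and a morphism $\varphi\colon\Sigma_0\to A$ such that
\begin{itemize}
\item[i)] $\lambda|_{\Sigma_0}=\varphi^*\omega_A$ for a $k$-eigenform $\omega_A$ on $A$, and
\item[ii)] $\varphi$ maps the zeros of $\lambda$ to torsion points.
\end{itemize}
\end{definition}

\begin{theorem}[M\"oller \cite{Mol06a,Mol06b}]\label{thm:moeller}
Over $\CC$, a quadratic differential that generates a Teichm\"uller curve is of
Veech type.
\end{theorem}

Indeed, $(\Sigma_0,\lambda)$ is then a Veech surface, and $k$ is its trace field.
Property i) is proved in \cite{Mol06a} and property ii) in \cite{Mol06b}. Being
of Veech type is an algebraic condition, so it is preserved by field isomorphisms.

\head{The $p$-adic primitive}
From now on we work over $\Qp$, with $\val(p)=1$ and $|z|=p^{-\val(z)}$. We let
$\calO$ be its ring of integers and $W\subset\calO$ that of the maximal
unramified extension of $\QQ_p$. We use the logarithm with $\log p=0$. A
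\emph{wide open} is the complement of finitely many closed discs, in distinct
residue classes, in a connected proper curve with good reduction. Open discs and
annuli are examples. Wide opens are simply connected as Berkovich spaces.

\begin{proposition}\label{prop:primitive}
Suppose that $q$ is of Veech type and that $\lambda$ has non-zero residue on some
annulus in $\Sigma$. After rescaling $q$, there are a field $F$ of degree at most
$4g-3$ over $\QQ_p$, an $F$-subspace $\Pi\subset\Qp$ of dimension at most one, and
a function $I\colon\Sigma(\Qp)\to\Qp/\Pi$ with the following properties.
\begin{itemize}
\item[i)] On every wide open in $\Sigma$ there are analytic units $g_j$ and
constants $\gamma_j\in F$ with $\lambda=\sum \gamma_j\dlog g_j$ and
$I=\sum \gamma_j\log g_j$.
\item[ii)] $I$ vanishes at the zeros of $\lambda$, and $I\circ\sigma=-I$.
\end{itemize}
\end{proposition}

\begin{proof}
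The rational character group of the toric part of the semistable reduction of $A$
is a $k$-vector space. Hence $A$ has good or totally degenerate reduction.

Suppose the reduction is good. Take a semistable model of $\Sigma_0$ in which a
circle of the given annulus reduces to an open subset of a rational component. By
Weil's extension theorem $\varphi$ extends to the smooth locus of the model, and
it contracts this component. So the circle maps into a residue polydisc of $A$.
There $\omega_A$ is exact, which contradicts the hypothesis on the residue.

Consequently $A=T/N$ for a torus $T$ and a lattice $N$, and homomorphisms of such
abelian varieties lift to the tori \cite{BL91}. Both $N\otimes\QQ$ and
$X^*(T)\otimes\QQ$ have dimension one over $k$. Let $\iota\colon k\to\Qp$ be the
eigenvalue of $\omega_A$, and let $F=\QQ_p(\iota(k))$. The $\iota$-eigenline in
$X^*(T)\otimes\Qp$ is defined over $F$. After rescaling we thus have
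$\omega_A=\sum\gamma_j\dlog\chi_j$ with characters $\chi_j$ and $\gamma_j\in F$.

The homomorphism $I_T=\sum\gamma_j\log\chi_j$ satisfies
$I_T\circ\alpha=\iota(\alpha)I_T$ for $\alpha\in k\cap\End(A)$. Therefore the
$F$-span $\Pi$ of $I_T(N)$ has dimension at most one. The induced homomorphism
$I_A\colon A(\Qp)\to\Qp/\Pi$ kills torsion. We let $I=I_A\circ\varphi$ on
$\Sigma_0$. If $\Sigma$ is disconnected, we extend it by $I\circ\sigma=-I$. Now i)
holds because $\varphi$ lifts to $T$ on simply connected domains, and $I$ vanishes
at the zeros of $\lambda$.

If $\Sigma$ is connected, then $\varphi+\varphi\circ\sigma$ maps $\Sigma$ into a
translate of an abelian subvariety on which $\omega_A$ vanishes. The element
$\sum\gamma_j\chi_j$ restricts to zero on the torus that uniformizes this
subvariety. Hence $I+I\circ\sigma$ is constant, and it vanishes at a zero of
$\lambda$.
\end{proof}

On a wide open in $\PP^1$ with holes centered at $\infty$ and at points $w_i$,
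every unit has the form $c\prod(w-w_i)^{n_i}(1+\epsilon)$ with $|\epsilon|<1$
pointwise. Hence there
\begin{equation}\label{eq:genuszero}
\lambda=\sum_i r_i\frac{dw}{w-w_i}+dG\quad\text{implies}\quad
r_i\in F\ \text{ and }\ I=\sum_i r_i\log(w-w_i)+G+\text{const}.
\end{equation}
In particular, on an annulus in $\Sigma$ with coordinate $x$ and
$\lambda=\sum\beta_nx^n\,dx/x$ we have
\begin{equation}\label{eq:annulus}
\beta_0\in F,\qquad I=\beta_0\log x+\sum_{n\neq0}\frac{\beta_n}{n}x^n+\kappa .
\end{equation}
We call $\kappa\in\Qp/\Pi$ the \emph{constant term} of $I$ with respect to $x$.

\section{Totally degenerate curves and local models}\label{sec:models}

In this section we fix the curve and the conventions for error terms, and we
compute $I$ on the rational pieces of the spectral cover.

\head{Orders of magnitude}
We choose an integer $D$, then a prime $\ell>2D^2$, and then a lower bound for
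$p$, all depending only on $g$. Let $\tau=|\pi|=p^{-1/\ell}$. We write $z=o(w)$ if
$|z|\leq p^{-c}|w|$ for a constant $c>0$ that depends only on $g$. Here $z$ or $w$
may also be a real number, which then stands for an absolute value. The constant
$c$ decreases a bounded number of times during the proof, and $p$ is large
compared to all the $1/c$. Thus $z=o(1)$ implies $|z^n/n|\leq|z|$ for $n\geq1$.
Moreover, every $o(1)$ is smaller than any element of valuation at most $C/p$,
where $C$ depends only on $g$. An estimate for an element of $\Qp/\Pi$ refers to a
suitable representative.

A real number is \emph{admissible} if it equals $\tau^\alpha p^\beta$ with
$\alpha,\beta\in\frac1D\ZZ$ and $|\alpha|\leq D$. Since $\ell>2D^2$, it determines
$\alpha$, which we call its \emph{depth}. Distinct admissible numbers differ by a
factor of at least $p^{1/D\ell}$, so that
\begin{equation}\label{eq:gap}
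r<r'\ \text{ implies }\ r=o(r')\qquad\text{for admissible $r,r'$.}
\end{equation}
All numbers that we call admissible below arise from $\tau$ and $|F^\times|$ by
products, quotients, square roots and cube roots. The number of these operations
is bounded in terms of $g$ alone, and $D$ is chosen to accommodate them. The
elements of $|F^\times|$ have depth zero.

An element $z\in\Qp^\times$ is \emph{tame} if $z^n\in p^\ZZ(1+o(1))$ for some $n$
prime to $p$. The elements of $F^\times$ and of $W^\times$ are tame, and so are
$\pi$ and the parameters $t_e$ of the bridges. Tame elements are closed under
products, quotients and roots of order prime to $p$. A tame element $z$ satisfies
\begin{equation}\label{eq:tame}
\log z=o(1),\qquad \val(z)\in\ZZ_{(p)},\qquad
\text{and}\quad z=1+o(1)\ \text{ if }\ |z-1|<1 .
\end{equation}
For a loop, $\val(\theta_e)>1/(p-1)$ gives $|\log t_e|=|\theta_e|$, so $t_e$ is
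not tame.

\head{The plumbed curve}
To each vertex $v$ of $\Gamma$ we attach a copy of $\PP^1$, and we identify the
three half-edges at $v$ with $0,1,\infty$. For each half-edge $h$ we choose a
M\"obius coordinate $x_h$ that permutes these three points and vanishes at $h$.
For each edge $e=\{h,h'\}$ we remove the discs $|x_h|\leq\tau$ and
$|x_{h'}|\leq\tau$, and we identify the annuli $\tau<|x_h|<1$ and
$\tau<|x_{h'}|<1$ by $x_hx_{h'}=t_e$. The result $X=X_t$ is a smooth projective
curve of genus $g$. These curves form the universal deformation of the stable
curve with dual graph $\Gamma$ \cite{IN97}. Hence the $X_t$ with
\eqref{eq:parameters} fill a non-empty open subset of $\M_g(\Qp)$.

Let $q\neq0$ be a holomorphic quadratic differential on $X$. On the annulus of
$e=\{h,h'\}$ we write
\begin{equation}\label{eq:laurent}
q=f_h(x_h)\Bigl(\frac{dx_h}{x_h}\Bigr)^2,\qquad
f_h(x)=\sum_{n\in\ZZ}c_{h,n}x^n,\qquad c_{h',-n}=t_e^nc_{h,n}.
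\end{equation}
We let $|f|_r$ be the supremum norm on the circle $|x|=r$. We let $M_v$ be the
Gauss norm of $q$ at $v$, so that $M_v=\max_n|c_{h,n}|$ for every $h$ at $v$. A
non-zero quadratic differential on $\PP^1$ that is holomorphic outside three
points has a pole of order at least two. Applying this to the reduction of $q$
gives
\begin{equation}\label{eq:norm}
M_v=\max\{|c_{h,n}| : h\text{ at }v,\ n\leq0\}.
\end{equation}
The same formula holds for any quadratic differential that is analytic on the
domain of $v$.

\emph{Until the end of the proof of Theorem~\ref{thm:local} we assume that $q$ is
of Veech type.} At a vertex where $M_v$ is maximal, \eqref{eq:laurent} and
\eqref{eq:norm} show that some $|c_{h,0}|$ equals $M_v$. This term dominates $f_h$
on $|x_h|=\tau^{1/2}$, so $\lambda$ has a residue $a$ with $|a|^2=M_v$. Thus
Proposition~\ref{prop:primitive} applies. Dividing $\lambda$ by $a\in F$ we
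arrange that $\max_vM_v=1$.

\head{Local models}
A \emph{chart} is either the domain of a vertex, together with a coordinate that
places the half-edges at $0,1,\infty$, or the annulus of an edge, together with a
coordinate $z=x_h/\rho$ where $\rho$ and $t_e/\rho$ are $o(1)$. The points
$0,1,\infty$, respectively $0,\infty$, are the \emph{nodes} of the chart. All
residue discs other than those of the nodes are contained in $X$.

\begin{definition}
We say that $q$ has the \emph{model} $\Lambda^2q^\flat$ in a chart if
$|\Lambda|^2\geq\tau^{4g}$, if $q^\flat$ is a rational quadratic differential of
Gauss norm one whose poles are at the nodes and have order at most four, and if
$q-\Lambda^2q^\flat$ has Gauss norm $o(\Lambda^2)$. Let $Z$ be the set of nodes
and zeros of $q^\flat$. The model is \emph{smooth} if the points of $Z$ have
distinct reductions.
\end{definition}

For a smooth model we have
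\begin{equation}\label{eq:margin}
q=\Lambda^2q^\flat\,(1+o(1))\qquad\text{outside discs of radius $o(1)$ about the points of $Z$.}
\end{equation}
Indeed, the bound for $q-\Lambda^2q^\flat$ persists on the residue discs contained
in $X$. At a node this difference is bounded by $p^C|\Lambda|^2$ on an annulus of
width bounded below, where $C$ depends only on $g$. By the three circle theorem it
is $o(\Lambda^2)$ on a thinner annulus. Taking the square root of
\eqref{eq:margin} identifies $\Sigma$ over this region with the normalized
spectral cover of $q^\flat$, in such a way that
$\lambda=\Lambda\lambda^\flat(1+o(1))$ with $\lambda^\flat=\sqrt{q^\flat}$.

\begin{lemma}\label{lem:rational}
Let $\Lambda^2q^\flat$ be a smooth model, with $q^\flat$ and $Z$ defined over $W$,
whose spectral cover has rational components. Write $\lambda^\flat$ as the sum of
$dH$ and a form with simple poles, where $H$ is an anti-invariant function defined
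over $W$. For a point $Q$ above $Z$ and a local parameter at $Q$ over $W$, let
$\kappa_Q$ and $H_Q$ be the constant terms of $I$ and $H$ on the annulus about
$Q$.
\begin{itemize}
\item[i)] For each component there is $C\in\Qp/\Pi$ with
$\kappa_Q=C+\Lambda H_Q+o(\Lambda)$ for all its points $Q$ above $Z$.
\item[ii)] If the cover is connected, then $C=o(\Lambda)$.
\item[iii)] Let $Q$ lie above a double zero $z_0$ of $q^\flat$ that is not a node,
and use the parameter $z-z_0$. If $|\log\Lambda|\leq1$, then
$\kappa_Q=o(\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a coordinate $w$ over $W$ on the component, with the points above $Z$ at
$\infty$ and at points $w_i$. By \eqref{eq:margin} the coefficients of the
Mittag-Leffler expansion of $\lambda/\Lambda-\lambda^\flat$ are $o(1)$, and the
$n$-th one is smaller by a further factor $p^{-c(n-1)}$. We integrate term by
term. Then \eqref{eq:genuszero} gives
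\[
I=C+\Lambda\Bigl(H+H'+\sum_i r_i\log(w-w_i)\Bigr),\qquad |r_i|\leq1,
\]
where $H'=o(1)$ outside the residue discs above $Z$. The constant terms of $H'$
are thus $o(1)$. Those of $\log(w-w_i)$ are logarithms of units of $W$ and lie in
$pW$. This proves i). For ii), evaluate $I+I\circ\sigma=0$ at a $W$-point outside
these residue discs.

For iii) we may assume $z_0=0$. By Weierstrass preparation
$q=\Lambda^2((z-b)^2-\delta^2)G(z)^2dz^2$ on the residue disc, where $b$ and
$\delta$ are $o(1)$ and $G$ is a unit of $W[[z]]$ up to $o(1)$. Replacing $z$ by
$z-b$ changes $\kappa_Q$ by $\sum_{n>0}\beta_nb^n/n=o(\Lambda)$, in the notation
of \eqref{eq:annulus}. So we may assume $b=0$. If $\delta=0$, then $\kappa_Q$ is
the value of $I$ at a zero of $\lambda$, and it vanishes.

If $\delta\neq0$, the preimage of the disc is the annulus $|\delta|^2<|w|<1$ with
$z=w+\delta^2/4w$, and
\[
\lambda=\Lambda\, G(z)(z^2-\delta^2)\frac{dw}{w}=\sum_n\beta_nw^n\frac{dw}w,\qquad
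\beta_0=-\tfrac12\Lambda G(0)\delta^2(1+o(1)).
\]
Since $\beta_0\in F$, the element $\Lambda\delta^2$ is tame, and so
$|\log\delta|\leq1$. We have $\beta_{-n}=\beta_n(\delta^2/4)^n$, and $I$ vanishes
at $w=\delta/2$. Therefore
\[
I=\beta_0\log(2w/\delta)+\sum_{n\neq0}\beta_nw^n/n .
\]
On the outer annulus $w/z$ is an integral power series in $\delta^2/z^2$ with
constant coefficient one. Hence $\kappa_Q$ is the sum of $\beta_0\log(2/\delta)$
and of terms bounded by $|\Lambda\delta^n/n|$ with $n>0$. All of them are
$o(\Lambda)$.
\end{proof}

\section{The elliptic models}\label{sec:elliptic}

In this section we show that the pieces of genus one that occur on the lower
levels are degenerate up to a negligible error. In the chart of a vertex we
consider the families
\begin{equation}\label{eq:pants}
q_u=\frac{x+u}{x(x-1)}\,dx^2\qquad\text{and}\qquad
q_u=\frac{(x-\frac12)^2+u}{x(x-1)}\,dx^2,
\end{equation}
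and in the chart of an edge the families
\begin{equation}\label{eq:neck}
q_u=\bigl(z^j+u+z^{-j'}\bigr)\frac{dz^2}{z^2},\qquad j,j'\in\{1,2\}.
\end{equation}
The spectral cover $E_u$ of $q_u$ has genus one unless $u$ is one of the
\emph{degenerate values}. These are $0,-1$ and $0,-\frac14$ for the two families
\eqref{eq:pants}. For \eqref{eq:neck} they are the roots of $u^2-4$ if $j=j'$, and
the roots of $4u^3+27$ otherwise.

We let $\lambda_u=\sqrt{q_u}$ and $\omega_u=2\,\partial_u\lambda_u$. The form
$\omega_u$ is the standard holomorphic form on $E_u$. At a degenerate value $E_u$
becomes nodal and $\omega_u$ acquires simple poles with unit residues. The form
$\lambda_u$ has double poles without residues. A pole of $q_u$ of order $j+2$,
where $j\in\{1,2\}$, contributes $-4/j$ to the cup product
$\sum\operatorname{Res}(\omega_u\int\lambda_u)$. Hence
\begin{equation}\label{eq:cup}
\langle\lambda_u,\omega_u\rangle\in\{-2,-4,-6,-8\}.
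\end{equation}
(These families are massless Seiberg--Witten curves, and \eqref{eq:cup} is a form
of Matone's relation \cite{Mat95}.)

\begin{proposition}\label{prop:elliptic}
Suppose that $q$ has the model $\Lambda^2q_u$ with $u\in\calO$, and that
$|\Lambda|$ is admissible of positive depth. Then $u=u_*+o(1)$ for a degenerate
value $u_*$.
\end{proposition}

\head{The crystal of the family}
Let $S$ be the $u$-line over $\ZZ_p$ minus the degenerate values. Let $\calH$ be
the anti-invariant part of the first de Rham cohomology of $E\to S$ with
logarithmic poles at the points above $Z$. It contains $H^1_{\mathrm{dR}}(E/S)$ as
a subbundle, which by \eqref{eq:cup} has the basis $\lambda_u,\omega_u$. For
$u\in S(\calO)$ the lattice $\calH_u$ defines a norm $\|\cdot\|$ on
$\calH_u\otimes\QQ$. We lift Frobenius to the $p$-adic completion of $S$ by
$u\mapsto u^p$. We use the following standard facts, see \cite{vdP86} and
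\cite{Col89} for a), and \cite{BBM82}, \cite{Kat72} and \cite{Ogu84} for b) and c).
\begin{itemize}
\item[a)] The space $\calH_u\otimes\QQ$ is the anti-invariant de Rham cohomology
of any wide open obtained from $E_u$ by removing closed discs about the points
above $Z$. It agrees with Monsky--Washnitzer cohomology, and so it is functorial
in the reduction.
\item[b)] Let $\Phi$ be induced by the relative Frobenius. Then $V=p\Phi^{-1}$ is
an integral operator over the completion of $S$, which specializes to maps
$\calH_u\to\calH_{u^p}$. On $H^1_{\mathrm{dR}}(E/S)$ it reduces modulo $p$ to the
Cartier operator. The latter is a horizontal surjection onto the Frobenius
pullback of the line spanned by $\omega$.
\item[c)] If $u$ and $u'$ have the same reduction, the isomorphism
$\calH_u\otimes\QQ\cong\calH_{u'}\otimes\QQ$ of a) is parallel transport for the
Gauss--Manin connection. In particular it is an isometry if
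$\val(u-u')>1/(p-1)$.
\end{itemize}
By b) there are regular functions $P$ and $R$ on $S\otimes\mathbb F_p$ with
\begin{equation}\label{eq:cartier}
V\lambda_u\equiv P(u)\,\omega_{u^p},\qquad V\omega_u\equiv R(u)\,\omega_{u^p}\pmod p .
\end{equation}

\begin{lemma}\label{lem:orders}
The orders of vanishing of $P$ and $R$ at the points of $S\otimes\mathbb F_p$ are
bounded independently of $p$.
\end{lemma}

\begin{proof}
This is Igusa's argument for the Hasse invariant. Write
$\nabla_{\partial_u}\omega=\alpha\lambda_u+\beta\omega$. The functions
$\alpha,\beta\in\QQ(u)$ do not depend on $p$, and they are regular on $S$. The
family has a nodal fiber, so it is not isotrivial and $\alpha\neq0$. Horizontality
gives $R=2P'$ and $R'=\alpha P+\beta R$. By surjectivity $P$ and $R$ have no common
zero. Hence the zeros of $P$ are simple, and at a zero of $R$ of order $n$ the
function $\alpha$ vanishes to order at least $n-1$.
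\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elliptic}]
Suppose first that $|u-u_*|<1$ for a degenerate value $u_*$. Consider a circle of
radius close to one about a pole of $\omega_{u_*}$. There the residue of
\[
\lambda_u=\lambda_{u_*}+\tfrac12(u-u_*)\,\omega_{u_*}+\cdots
\]
has absolute value $|u-u_*|$. It differs from $m/\Lambda$ by $o(1)$, where
$m\in F$ is the residue of $\lambda$. If $|u-u_*|$ exceeds this error, then it
equals the admissible number $|m/\Lambda|<1$. In both cases $u-u_*=o(1)$, by
\eqref{eq:gap}.

It remains to exclude $u\in S(\calO)$. In this case the model is smooth, so
$\lambda/\Lambda$ defines a class $\xi\in\calH_u\otimes\QQ$. We claim that
\begin{equation}\label{eq:class}
\xi=[\lambda_u]+o(1),\qquad\text{and hence}\qquad\|\xi\|=1 .
\end{equation}
Indeed, consider the expansion of $\lambda/\Lambda-\lambda_u$ at a point above
$Z$. By \eqref{eq:margin} its polar terms of order at least two have a primitive
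whose coefficients are $o(1)$ and tend to zero. Together with the form itself,
these primitives give a \v Cech cocycle of the logarithmic de Rham complex all of
whose entries are $o(1)$.

Let $L_u\subset\calH_u\otimes\QQ$ be the $F$-span of the classes
$\dlog(\phi/\sigma^*\phi)$, where $\phi$ is a unit on one of the wide opens in a).
Proposition~\ref{prop:primitive} gives $\Lambda\xi\in L_u$. Such a class depends
only on the reduction of $\phi$, normalized to norm one, and every unit on the
reduction lifts. Therefore the spaces $L_u$ are preserved by the isomorphisms in
c). They are also preserved by $V$, since
$\Phi(\dlog\bar\phi^{(p)})=p\dlog\bar\phi$. If $u\in W$, then $L_u$ is spanned by
classes defined over $W[1/p]$, so its non-zero elements have norm in
$|F^\times|$.

Let $u_n=u^{p^n}$ and $\xi_n=V^n\xi$. Let $s_n>0$ be the valuation of the
difference between $u_n$ and the Teichm\"uller representative of its reduction.
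Then $s_{n+1}\geq\min(ps_n,1)$, and we let $n$ be the least index with
$s_n\geq2/p$. By c) and the preceding paragraph, $\|\xi_n\|$ is zero or lies in
$|F^\times|\,|\Lambda|^{-1}$. It is at most one, and it is not equal to one because
$|\Lambda|$ has positive depth. So $\xi_n=o(1)$ by \eqref{eq:gap}. In particular
$n\geq1$.

On the other hand, \eqref{eq:cartier} and \eqref{eq:class} give
\[
\xi_n=P(u_0)R(u_1)\cdots R(u_{n-1})\,\omega_{u_n}+o(1).
\]
The error does not depend on $n$, since $V$ is integral. By
Lemma~\ref{lem:orders} the product has valuation at most
$C(s_0+\dots+s_{n-1})\leq 4C/p$, with an absolute constant $C$. For large $p$ this
contradicts $\xi_n=o(1)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We first show that $q$ has a model defined over $W$, with tame scale, at two leaves
of $\Gamma$. We then extract a period from each of the two loops.

\subsection{Good vertices}

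\begin{definition}
A vertex $v$ is \emph{good} if $q$ has a model $\Lambda^2q^\flat$ at $v$ such that
$\Lambda$ is tame, $|\Lambda|$ is admissible of depth $\geq0$, $q^\flat$ is defined
over $W$, and one of the following holds.
\begin{itemize}
\item[i)] The poles of $q^\flat$ have order at most two. We then call $v$
\emph{regular}.
\item[ii)] The differential $q^\flat$ is a degenerate member of one of the
families \eqref{eq:pants}, and the node $\infty$ belongs to a bridge. We call this
bridge and its half-edge at $v$ \emph{incoming}.
\end{itemize}
\end{definition}

At a half-edge $h$ that is not incoming, the reduction of $q^\flat$ has order
$k-2$ for some $k\in\{0,1,2\}$. We call $k$ the \emph{slope} of $h$. Thus
$c_{h,k}$ is tame, $|c_{h,k}|=M_v$, and $c_{h,n}=o(M_v)$ for $n<k$.

\begin{lemma}\label{lem:regular}
Let $h$ be a half-edge at a vertex $v$ with $M_v\geq\tau^{4g}$, and suppose that
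$c_{h,n}=o(M_v)$ for all $n<0$. Then $c_{h,0}=o(M_v)$, or $c_{h,0}=a^2(1+o(1))$
with $a\in F^\times$. If the hypothesis holds for all three half-edges at $v$, then
$v$ is regular.
\end{lemma}

\begin{proof}
We also have $|c_{h,-n}|\leq\tau^n$ for $n>0$. Hence on a suitable circle
$|f_h-c_{h,0}|\leq\epsilon M_v$ with $\epsilon=o(1)$. Either
$|c_{h,0}|\leq\epsilon^{1/2}M_v$, or the cover splits over this circle and the
residue $a\in F$ of $\lambda$ satisfies $a^2=c_{h,0}(1+o(1))$.

For the last claim, \eqref{eq:norm} shows that one of the residues satisfies
$|a|^2=M_v$. We take it as $\Lambda$. Each of the three numbers
$c_{h,0}/\Lambda^2$ is an element of $W$ up to $o(1)$. Let $q^\flat$ be the
differential with at most double poles that has these elements as its leading
coefficients. By \eqref{eq:norm} it gives a model.
\end{proof}

\begin{lemma}\label{lem:neck}
Let $h$ be a half-edge of slope $k\geq1$ at a good vertex $v$. There is a
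polynomial $B_h=b_1x+b_2x^2$ with the following properties.
\begin{itemize}
\item[i)] Each non-zero $b_j$ is tame, and $|b_j|$ is admissible of depth $\geq0$.
Moreover $\max|b_j|=M_v$.
\item[ii)] For $\tau\leq r=o(1)$ we have
$\bigl|\sum_{n\geq1}c_{h,n}x^n-B_h\bigr|_r=o(|f_h|_r)$.
\item[iii)] If $|b_1|r=|b_2|r^2$, then this common value lies in $|F^\times|$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $h$. If $k=1$, take $B=c_1x$. If $k=2$, write
$f=c_2x^2(1+f_++f_-)$, where $f_+$ and $f_-$ collect the positive and the negative
powers of $x$. The coefficients of $f_+$ are integral and those of $f_-$ are
$o(1)$. The cover splits over circles of radius close to one. The residue $m\in F$
of $\lambda$ there is $\sqrt{c_2}$ times the coefficient of $x^{-1}$ in
\[
\sum_{i\geq0}\binom{1/2}{i}f_-^i\,(1+f_+)^{1/2-i}.
\]
Hence $2m\sqrt{c_2}$ differs from $c_1(1+o(1))$ by at most
$\max_{n\leq0}|c_n|$, and this maximum is at most $|f|_r$. So
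$B=2m\sqrt{c_2}\,x+c_2x^2$ satisfies i) and ii). The common value in iii) is
$|m|^2$.
\end{proof}

\subsection{The descent to the leaves}

\begin{proposition}\label{prop:descent}
At least two leaves of $\Gamma$ are good.
\end{proposition}

\begin{proof}
A vertex with $M_v=1$ is regular by \eqref{eq:laurent} and
Lemma~\ref{lem:regular}. We start from such a vertex and repeat the following
step.

\emph{Let $v$ be good, let $e=\{h,h'\}$ be a bridge that is not incoming at $v$,
and let $\Gamma'$ be the component of $\Gamma\setminus e$ that does not contain
$v$. Then $\Gamma'$ has a good vertex $w$ with $M_w\geq\tau^2M_v$, and no edge
other than $e$ is incoming at $w$.}

If $w$ is not a leaf, we continue along a bridge at $w$ that points away from $v$.
After at most $2g-3$ steps we reach a good leaf, and all norms along the way are
at least $\tau^{4g-6}$. The initial vertex is either itself a leaf or has three
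bridges. So we obtain two good leaves.

To prove the step, let $h$ be at $v$ and $h'$ at $v'$, and let $M$ be the maximum
of $M_w$ over $\Gamma'$. Then $M\geq M_{v'}\geq\tau^2M_v$ by \eqref{eq:laurent}.
For all half-edges at vertices of $\Gamma'$, except for $h'$, the coefficients of
negative index are bounded by $\tau M$. If $M$ is attained at a vertex other than
$v'$, then that vertex is regular by Lemma~\ref{lem:regular}. So let $M=M_{v'}$.
If $h$ has slope zero, then $M\geq|c_{h,0}|=M_v$. The bound then holds for $h'$ as
well, and $v'$ is regular.

Now let $h$ have positive slope. By Lemma~\ref{lem:neck} for $r=\tau$, the polar
part of $f_{h'}$ is $B_h(t_e/x_{h'})+o(M)$. The number $\mu=|B_h|_\tau$ is
admissible of positive depth, and $\mu\leq M$.

Suppose that $\mu<M$. By \eqref{eq:norm} one of the coefficients of index zero at
$v'$ has absolute value $M$. It dominates its Laurent series on circles of radius
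close to one, so $M\in|F^\times|$ by \eqref{eq:annulus}. Then $\mu=o(M)$ by
\eqref{eq:gap}, and $v'$ is regular.

Suppose finally that $\mu=M$. Since $M$ has positive depth,
Lemma~\ref{lem:neck}~iii) and \eqref{eq:gap} show that exactly one term $b_jt_e^j$
has absolute value $M$, and that the other is $o(M)$. We let $\Lambda^2=b_jt_e^j$,
which is tame. At the other two half-edges of $v'$ the coefficient of index zero
is $o(M)$, by Lemma~\ref{lem:regular} and \eqref{eq:gap}. In the coordinate
$x=1/x_{h'}$ the $j$-th family in \eqref{eq:pants} has the expansion
\[
q_u=\bigl(x^j+u+\text{const}+O(x^{-1})\bigr)\,\frac{dx^2}{x^2}
\]
at $\infty$, and it has at most simple poles at $0$ and $1$. We choose
$u\in\calO$ to match $c_{h',0}/\Lambda^2$. By \eqref{eq:norm}, $\Lambda^2q_u$ is
then a model of $q$ at $v'$. By Proposition~\ref{prop:elliptic} we may replace $u$
by a degenerate value. Hence $v'$ is good, with incoming edge $e$.
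\end{proof}

\subsection{The period of a loop}

\begin{proposition}\label{prop:loop}
Let $v$ be one of the good leaves found in Proposition~\ref{prop:descent}, and let
$t=\pi(1+\theta)$ be the parameter of its loop. Then $\Pi$ contains the product of
a tame element and an element $y$ with
\[
|y|=|\theta|\qquad\text{or}\qquad|y-1|=|\theta| .
\]
\end{proposition}

\begin{proof}
Let $h,h'$ be the half-edges of the loop, and let $x=x_h$ and
$c_0=c_{h,0}=c_{h',0}$. Suppose that the cover splits over a subannulus of the
loop, and that $\lambda$ has residue $a$ with respect to $x$ on one sheet. By
\eqref{eq:annulus} the constant terms of $I$ on this sheet with respect to $x_h$
and $x_{h'}$ satisfy
\begin{equation}\label{eq:jump}
\kappa_{h'}-\kappa_h=a\log t\qquad\text{in }\Qp/\Pi .
\end{equation}
The slopes of $h$ and $h'$ are both zero or both positive.

\head{The slopes are zero}
Then $v$ is regular. The cover splits over the loop, with a residue $a\in F$ such
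that $|a|^2=M_v$. We replace $q^\flat$ by a lift of its reduction that has the
same orders of zeros and poles, so that the model is smooth. Its spectral cover
has rational components and $\lambda^\flat$ has simple poles. Thus
Lemma~\ref{lem:rational} applies with $H=0$.

If the cover is connected, then $\kappa_h$ and $\kappa_{h'}$ are $o(a)$ by
Lemma~\ref{lem:rational}~ii). If $q^\flat$ has a double zero away from the nodes,
the same holds by Lemma~\ref{lem:rational}~iii). In the remaining case $q^\flat$ is
the square of a form whose only poles are at $h$ and $h'$. The two residues of this
form are opposite, so both ends of our sheet lie on the same component, and
$\kappa_{h'}-\kappa_h=o(a)$ by Lemma~\ref{lem:rational}~i). In all three cases
\eqref{eq:jump} gives $a(\log t+o(1))\in\Pi$, and $y=\log t+o(1)$ satisfies
$|y|=|\theta|$.

\medskip
From now on the slopes are positive. By Lemma~\ref{lem:neck},
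\begin{equation}\label{eq:loop}
f_h(x)=B_h(x)+c_0+B_{h'}(t/x)+o(|f_h|_r)\qquad\text{on }|x|=r,
\end{equation}
whenever $r$ and $\tau/r$ are $o(1)$. There is a unique radius $r_0$ with
$|B_h|_{r_0}=|B_{h'}|_{\tau/r_0}$, and we call this common value $\mu$. Since
$M_vr^2\leq|B_h|_r\leq M_vr$, and likewise for $h'$, we have
$\tau^{2/3}\leq r_0\leq\tau^{1/3}$ and $\mu\geq\tau^2M_v$. Let $b_jx^j$ and
$b'_{j'}(t/x)^{j'}$ be terms of $B_h(x)$ and $B_{h'}(t/x)$ of norm $\mu$ at the
radius $r_0$. Then
\[
\mu^{j+j'}=|b_j|^{j'}\,|b'_{j'}|^{j}\,\tau^{jj'},
\]
so $\mu$ is admissible of positive depth. By Lemma~\ref{lem:neck}~iii) and
\eqref{eq:gap} the other two terms have norm $o(\mu)$ at this radius.

\head{The slopes are positive and $|c_0|>\mu$}
The cover splits over $|x|=r_0$, with a residue $a\in F$ such that $|a|^2=|c_0|$.
Hence $\mu=o(c_0)$ and $c_0=a^2(1+o(1))$. Let $r_1>r_0$ be the radius with
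$|B_h|_{r_1}=|c_0|$. It is $o(1)$, because $c_0=o(M_v)$.

If $|b_2|r_1^2=|c_0|$ we use the chart $z=\sqrt{b_2}\,x/a$, and otherwise the
chart $z=b_1x/a^2$. By \eqref{eq:loop} and \eqref{eq:gap}, $q$ has there the model
$a^2\eta^2dz^2/z^2$ with
\[
\eta^2=1+\alpha z+z^2\qquad\text{respectively}\qquad\eta^2=1+z .
\]
Here $b_1/(a\sqrt{b_2})$ is integral and is zero or tame, with admissible absolute
value. So we may take $\alpha\in W$, and we take $\alpha=\pm2$ if this holds for
the reduction. Lemma~\ref{lem:rational} now applies with $H=\eta$, respectively
$H=2\eta$. We have $C=o(a)$. For $\alpha=\pm2$ this follows from
Lemma~\ref{lem:rational}~iii), since $H$ vanishes at the double zero. Otherwise it
follows from Lemma~\ref{lem:rational}~ii).

Our sheet is the one with $\eta=1$ at $z=0$, and $z/x$ is tame. Therefore
$\kappa_h=na+o(a)$ with $n\in\{1,2\}$. The residue with respect to $x_{h'}$ is
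$-a$, so in the same way $\kappa_{h'}=-n'a+o(a)$ with $n'\in\{1,2\}$. Now
\eqref{eq:jump} gives
\[
(n+n')\,a\,y\in\Pi\qquad\text{with}\qquad y=1+\frac{\log t}{n+n'}+o(1),
\]
and $|y-1|=|\theta|$.

\head{The slopes are positive and $|c_0|\leq\mu$}
Choose $\rho$ and $\Lambda$ with $b_j\rho^j=b'_{j'}(t/\rho)^{j'}=\Lambda^2$. Then
$|\rho|=r_0$ and $|\Lambda|^2=\mu$, and
\begin{equation}\label{eq:scale}
\Lambda\,(1+\theta)^{-s}\ \text{ is tame for }\ s=\frac{jj'}{2(j+j')}\in\ZZ_p^\times .
\end{equation}
In particular $|\log\Lambda|\leq1$. By \eqref{eq:loop}, in the chart $z=x/\rho$
the differential $q$ has the model $\Lambda^2q_u$, with $q_u$ as in
\eqref{eq:neck}. By Proposition~\ref{prop:elliptic} we may take $u$ to be a
degenerate value. By symmetry we may assume $j\geq j'$. Then $\lambda_u=dH$ is
exact, as the following table shows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
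(j,j')&z^j+u+z^{-j'}&\text{double zero}&H&H(z_0)\\\hline
(1,1)&(z-z_0)^2/z&z_0^2=1&2(z+z_0)\,z^{-1/2}&4\sqrt{z_0}\\
(2,1)&(z-z_0)^2(z+2z_0)/z&2z_0^3=1&(z+2z_0)^{3/2}z^{-1/2}&\sqrt{27}\,z_0\\
(2,2)&(z-z_0^2/z)^2&z_0^4=1&z+z_0^2/z&2z_0
\end{array}
\]
In the first two rows the cover is connected, and Lemma~\ref{lem:rational} gives
$\Lambda H(z_0)+o(\Lambda)\in\Pi$. In the third row we apply
Lemma~\ref{lem:rational}~i) and iii) to the two double zeros $\pm z_0$ on one
component and subtract, with the same result. Since $H(z_0)\in W^\times$,
\eqref{eq:scale} proves the claim with $y=(1+\theta)^s$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:local} and Theorem~\ref{thm:global}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If $X_t$ lies on a Teichm\"uller curve, then by Theorem~\ref{thm:moeller} it
carries a differential of Veech type. Proposition~\ref{prop:descent} and
Proposition~\ref{prop:loop} give two different loops, with parameters $\theta$ and
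$\theta'$, and corresponding elements $y$ and $y'$. The space $\Pi$ has dimension
at most one over $F$, and the elements of $F^\times$ are tame. Hence $y/y'$ is
tame.

If $|y|=|\theta|$ or $|y'|=|\theta'|$, then \eqref{eq:parameters} shows that
$\val(y/y')=i/p$ for an integer $i$ with $0<|i|\leq g+1$. This number is not in
$\ZZ_{(p)}$. Otherwise $|y/y'-1|=\max(|\theta|,|\theta'|)$, since
$|\theta|\neq|\theta'|$. This is less than one but not $o(1)$. Both cases
contradict \eqref{eq:tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Fix $p$ as in Theorem~\ref{thm:local}, and let $\Omega\subset\M_g(\Qp)$ be the open
set given by \eqref{eq:parameters}. Choose a dense Zariski open subset
$U\subset\M_g$ and a finite \'etale map $\psi\colon U\to U'$ onto an open subset of
$\mathbb A^{3g-3}$, both over $\QQ$. Choose $X_0\in\Omega\cap U(\Qp)$. Let $K$ be a
number field with a complex place, and with a place above $p$ over whose
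completion $X_0$ is defined.

Let $Y\in U(\CC)$. We use Hilbert's irreducibility theorem in Ekedahl's form
\cite{Eke90}: since $U$ is geometrically irreducible, the points $b\in U'(K)$ whose
fiber $\psi^{-1}(b)$ is irreducible over $K$ satisfy weak approximation. Take such
a point $b$ close to $\psi(X_0)$ at the $p$-adic place and close to $\psi(Y)$ at the
complex place. By the inverse function theorem its fiber has a $p$-adic point in
$\Omega$ and a complex point $Y'$ close to $Y$. Since the fiber is irreducible, the
two points correspond under some isomorphism $\Qp\cong\CC$. By
Theorem~\ref{thm:local} the point $Y'$ lies on no Teichm\"uller curve. Its degree
is at most $d=[K:\QQ]\deg\psi$, which does not depend on $Y$.
\end{proof}

\head{Summary of notation}
\begin{center}
\begin{tabular}{l|l}
$\Sigma$, $\sigma$, $\lambda$ & normalized spectral cover of $(X,q)$, its involution, and $\sqrt q$\\
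$F$, $\Pi$, $I$ & field of residues, $F$-span of the periods, primitive of $\lambda$\\
$\kappa$ & constant term of $I$ on an annulus, see \eqref{eq:annulus}\\
$W\subset\calO$ & unramified integers and all integers of $\Qp$\\
$t_e=\pi(1+\theta_e)$, $\tau$ & plumbing parameters and their absolute value\\
$f_h$, $c_{h,n}$ & Laurent expansion of $q$ at a half-edge, see \eqref{eq:laurent}\\
$M_v$ & Gauss norm of $q$ at the vertex $v$\\
$\Lambda^2q^\flat$ & model of $q$ in a chart\\
$B_h$ & leading positive part of $f_h$, see Lemma~\ref{lem:neck}
\end{tabular}
\end{center}

\end{document}
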